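\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakq}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\re}{Re}

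\begin{document}

\title{Optimal averaging operators on $\SU(3)$ and the five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k=3,4,6,8$ we construct $k$ elements of $\SU(3)$ whose averaging operator on the functions of mean zero on $\SU(3)$, and on $S^5$, has the least possible norm $2\sqrt{k-1}/k$.
\end{abstract}

\maketitle

\section{Introduction}

Lubotzky, Phillips and Sarnak \cite{LPS} constructed sets of $k$ rotations of $S^2$ whose averaging operator has norm exactly $2\sqrt{k-1}/k$ on the functions of mean zero. This number, the Kesten bound, is a lower bound for any $k$ isometries of any sphere, and for any $k$ elements of a compact Lie group of positive dimension (see Proposition \ref{lower}). Their sets come from quaternions, so they concern the groups $\SO(3)$ and $\SU(2)$ and the spheres $S^2$ and $S^3$.

The problem of extending this theorem to larger spheres and groups has been studied by several authors. Clozel \cite{Clozel} reached the Kesten bound up to a multiplicative constant on odd-dimensional spheres. Oh \cite{Oh} gave estimates for all compact simple groups. Evra and Parzanchevski \cite{EP1}, and later Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}, constructed golden gates in $\PU(3)$ from transitive actions on two-dimensional buildings and on biregular trees. The Cayley graphs that arise there contain triangles, and the norms stay strictly above the Kesten bound. As far as we know, no set of $k\geq 3$ elements attaining the bound was known in a compact simple group of rank greater than one, or on a sphere of dimension greater than three.

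This paper shows that such sets exist in $\SU(3)$, and hence on $S^5$, for $k=3,4,6,8$ (Theorem \ref{exist} and Corollary \ref{spaces}). The smallest one is explicit. Let $X,Y\in\SU(3)$ be non-scalar matrices of order $3$ with
$$\tr(XY^{-1})=\frac{\sqrt{-2}}{2},\qquad (\tr XY)^3=\frac{6+3\sqrt{-2}}{4}.$$
Then $1+XY^{-1}+X^{-1}Y$ has norm at most $2\sqrt2$ in every non-trivial irreducible representation of $\SU(3)$ (Theorem \ref{explicit}).

We work with definite unitary groups of division algebras of degree $3$ over an imaginary quadratic field $E$. At a prime $p$ that ramifies in $E$ the building of such a group is a regular tree. If a $\{p\}$-arithmetic congruence subgroup acts freely on this tree with two orbits of vertices, then the adjacency operator is described by a sum of $p+1$ group elements, and the Ramanujan property gives exactly the Kesten bound (Theorem \ref{main}). Such an action comes from a one-class genus without automorphisms. We obtain these genera from four division algebras that occur, with an involution of signature $(2,1)$, in the classification of fake projective planes by Prasad and Yeung \cite{PY}.

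Unlike the sets in \cite{LPS}, our sets are not closed under inversion; the lower bound holds with or without this condition. We do not decide whether a symmetric subset of $\SU(3)$ attains it, nor whether it is attained in other groups of higher rank. The sets and their consequences are listed in Section \ref{list}.

\section{Averaging operators}

Let $C$ be a compact connected Lie group. For a finite subset $S\subset C$ and a unitary representation $\rho$ of $C$ put
$$\rho(S):=\sum_{s\in S}\rho(s).$$
If $M$ is a homogeneous space of $C$, then $\rho_M$ denotes the representation on the space $L^2_0(M)$ of square integrable functions of mean zero. We write $\lambda$ for the regular representation of the abstract group $\langle S\rangle$.

The following bound goes back to \cite{Kesten} and \cite{LPS}. For sets that are not symmetric see also \cite{Pisier}.

\begin{prop}\label{lower}
If $\dim M>0$ and $|S|=k\geq 2$, then
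$$\|\rho_M(S)\|\geq\|\lambda(S)\|\geq 2\sqrt{k-1}.$$
\end{prop}

\begin{proof}
The first inequality holds for every measure preserving action on a probability space without atoms \cite[Theorem 3.1]{PLP}. The number $\|\lambda(S)\|$ is the norm of the adjacency operator of the $k$-regular bipartite graph on $\langle S\rangle\times\{0,1\}$ that joins $(g,0)$ to $(sg,1)$ for $s\in S$. At every vertex this graph has at least as many closed walks of each length as the $k$-regular tree. The adjacency operator of the tree has spectrum $[-2\sqrt{k-1},2\sqrt{k-1}]$, which gives the second inequality.
\end{proof}

\begin{definition}
A subset $S\subset C$ with $k\geq3$ elements is called {\em optimal} if $\|\rho(S)\|\leq2\sqrt{k-1}$ for every non-trivial irreducible unitary representation $\rho$ of $C$.
\end{definition}

\begin{remark}\label{invariance}
If $S$ is optimal, then so are $S^{-1}$ and the image of $S$ under any automorphism of $C$.
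\end{remark}

\section{Unitary groups of division algebras}

Let $E=\Q(\sqrt{-d})\subset\C$ be an imaginary quadratic field with $d\neq3$ square-free, and let $\chi$ be its quadratic character. Let $q$ be a prime that splits in $E$ as $\frakq\overline{\frakq}$. We denote by $D$ the central division algebra of degree $3$ over $E$ whose local invariants are $1/3$ at $\frakq$, $-1/3$ at $\overline{\frakq}$ and $0$ elsewhere.

The algebra $D$ has an involution $*$ that induces complex conjugation on $E$ \cite[Chapter 10]{Scharlau}. After twisting by a suitable hermitian element we may assume that $*$ is positive. Then $D\otimes_E\C\cong\C^{3\times3}$, with $*$ corresponding to the conjugate transpose. We consider the algebraic groups over $\Q$
$$U:=\{g\in D\mid g^*g=1\},\qquad G:=\{g\in U\mid\Nrd(g)=1\},$$
and identify $U(\R)$ with $\Un(3)$ and $G(\R)$ with $\SU(3)$.

\subsection{Completions}

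\begin{remark}\label{local}
For a prime $\ell$ the following cases occur.
\begin{itemize}
\item $\ell=q$. Then $U(\Q_q)\cong D_{\frakq}^\times$, and $G(\Q_q)$ is the compact group of elements of reduced norm $1$. It has a normal pro-$q$ subgroup of index $q^2+q+1$.
\item $\ell\neq q$ splits in $E$. Then $U(\Q_\ell)\cong\GL_3(\Q_\ell)$.
\item $\ell$ does not split in $E$. Then $U(\Q_\ell)$ is the unitary group of the form $x_1\overline{y}_3+x_2\overline{y}_2+x_3\overline{y}_1$ on $E_\ell^3$.
\end{itemize}
\end{remark}

\begin{remark}\label{tree}
Let $p$ be a prime that ramifies in $E$, and let $\nu$ be the normalized valuation of $E_p$. We use the following facts, which include the case $p=2$; see \cite[1.15, 2.10, 3.11]{Tits}.
\begin{enumerate}
\item The building $\calT$ of $G(\Q_p)$ is a $(p+1)$-regular tree with two types of vertices. The group $G(\Q_p)$ is transitive on the vertices of each type. The vertex stabilizers are parahoric subgroups with reductive quotient $\mathrm{SL}_2$ or $\mathrm{PGL}_2$.
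\item The group $U(\Q_p)$ acts on $\calT$ preserving the types, with compact open vertex stabilizers. The kernel of the action is its center.
\item The matrix $\diag(c,\varepsilon,\overline{c}^{-1})$ with $\varepsilon\overline{\varepsilon}=1$ translates the standard apartment by $2|\nu(c)|$ edges. Every hyperbolic element of $U(\Q_p)$ is conjugate to such a matrix.
\end{enumerate}
\end{remark}

\subsection{Genera and their masses}

For every prime $\ell\neq q$ that is unramified in $E$ choose a hyperspecial subgroup $P_\ell\leq U(\Q_\ell)$. So $P_\ell$ is $\GL_3(\Z_\ell)$ or the stabilizer of the standard lattice in $E_\ell^3$, in suitable coordinates as in Remark \ref{local}. We require that for almost all $\ell$ the group $P_\ell$ consists of the unitary elements in the completion of one fixed order of $D$.

Let $\A$ be the adele ring of $\Q$ and $\A_f$ its finite part.

\begin{definition}\label{level}
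A subgroup $K=\prod_\ell K_\ell$ of $G(\A_f)$ is called {\em standard of index $e$} if
\begin{itemize}
\item $K_\ell=P_\ell\cap G(\Q_\ell)$ for all $\ell\neq q$ that are unramified in $E$,
\item $K_\ell$ is the stabilizer of a vertex for all $\ell$ that ramify in $E$,
\item $K_q$ is an open subgroup of index $e$ in $G(\Q_q)$.
\end{itemize}
The {\em genus} of $K$ is the finite set $G(\Q)\backslash G(\A_f)/K$. Its {\em mass} is
$$\mass(K):=\sum_g|G(\Q)\cap gKg^{-1}|^{-1},$$
where $g$ runs through representatives of the classes in the genus.
\end{definition}

The groups in this sum are finite, since $G(\R)$ is compact.

\begin{prop}\label{mass}
If $K$ is standard of index $e$, then
$$\mass(K)=\frac{e}{48}\,(q-1)(q^2-1)\,|L(-2,\chi)|.$$
\end{prop}

\begin{proof}
The mass is proportional to the index, so we may assume that $e=1$. Then all $K_\ell$ are parahoric. Prasad's formula \cite{Prasad}, in the form given in \cite[Section 2]{GHY}, states that
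$$\mass(K)=\frac14\,|\zeta(-1)L(-2,\chi)|\prod_\ell
\frac{\ell^{-N(H^0_\ell)}\,|H^0_\ell(\mathbb{F}_\ell)|}{\ell^{-N(H_\ell)}\,|H_\ell(\mathbb{F}_\ell)|}.$$
Here $H_\ell$ is the reductive quotient of $K_\ell$ and $N$ counts the positive roots. The group $H^0_\ell$ is the reductive quotient of a special parahoric subgroup of the quasi-split inner form, taken hyperspecial when possible.

The local factor is $1$ if $K_\ell$ is hyperspecial. It is also $1$ at the ramified primes, because $\mathrm{SL}_2(\mathbb{F}_\ell)$ and $\mathrm{PGL}_2(\mathbb{F}_\ell)$ have the same order. At $q$ we have $H^0_q=\mathrm{SL}_3$, and $H_q$ is a torus with $q^2+q+1$ points. So the factor at $q$ is $(q-1)(q^2-1)$. Finally $\zeta(-1)=-1/12$.
\end{proof}

\section{Transitive actions on regular trees}

The passage from class number one to a transitive action on a building is a standard device; see \cite{LPS} for quaternions, \cite{EP1} for hermitian lattices and \cite{KN} for lattice chains. Division algebras were used to exclude non-tempered automorphic representations of unitary groups in \cite{Clozel}, and for graphs in \cite{BC, BFG}. Evra and Parzanchevski \cite{EP2} applied the Ramanujan property on the regular tree at a ramified prime to the distribution of points in $\PU(3)$. The arithmetic group of their gate set has torsion and is far from transitive. For the exact Kesten bound we need an action that is both free and transitive on each type of vertices.

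\subsection{$\{p\}$-arithmetic groups}

Fix a prime $p$ that ramifies in $E$ and an edge $\{u,w\}$ of $\calT$. Let $K$ be standard and put
$$K^p:=\prod_{\ell\neq p}K_\ell,\qquad\Gamma:=\{\gamma\in G(\Q)\mid\gamma\in K_\ell\text{ for all }\ell\neq p\}.$$
Then $\Gamma$ is a subgroup of $\SU(3)$ that acts on $\calT$. For a vertex $v$ let $K(v)$ be the product of $K^p$ and the stabilizer of $v$ in $G(\Q_p)$. It is standard of the same index as $K$.

\begin{lemma}\label{transitive}
Assume that $\mass(K)=1$ and that $\Gamma$ is torsion-free. Then $G(\A_f)=G(\Q)K(v)$ for every vertex $v$, and $\Gamma$ acts simply transitively on the vertices of each type.
\end{lemma}

\begin{proof}
The stabilizer of $v$ in $\Gamma$ is the finite group $G(\Q)\cap K(v)$, so it is trivial. By Proposition \ref{mass} the genus of $K(v)$ has mass $1$. The class of the identity already contributes $1$, so there is no other class.

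Now let $g\in G(\Q_p)\leq G(\A_f)$ and write $g=\gamma\kappa$ with $\gamma\in G(\Q)$ and $\kappa\in K(v)$. The components away from $p$ show that $\gamma\in\Gamma$, and the component at $p$ shows that $\gamma v=gv$. Transitivity follows from Remark \ref{tree} (1).
\end{proof}

In this situation the set
$$S:=\{s\in\Gamma\mid sw\text{ is adjacent to }u\}$$
has $p+1$ elements and contains $1$. The neighbors of $u$ are the vertices $sw$ and the neighbors of $w$ are the vertices $s^{-1}u$, for $s\in S$. The quotient $\Gamma\backslash\calT$ consists of two vertices joined by $p+1$ edges, so $\Gamma$ is free on $S\setminus\{1\}$ \cite[I.3.3]{Serre}.

\subsection{The spectrum of the adjacency operator}

We need the following known case of the Ramanujan conjecture.

\begin{theorem}[Rogawski, Harris--Taylor]\label{ramanujan}
Let $\pi$ be an irreducible subrepresentation of $L^2(U(\Q)\backslash U(\A))$ with $\dim\pi_\infty>1$. Then $\pi_\ell$ is tempered for every prime $\ell$ that does not split in $E$.
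\end{theorem}

This combines two published results. Since $D$ is a division algebra, $\pi$ corresponds to a stable $L$-packet of the quasi-split unitary group \cite[Section 14.6, Theorem 14.6.3]{Rog}. As $\pi$ is not a character, the base change $\Pi$ of this packet to $\GL_3(\A_E)$ is cuspidal, and it is compatible with local base change at all places \cite[Sections 13.2, 13.3]{Rog}. It is conjugate self-dual, regular algebraic, and square integrable at $\frakq$. By \cite[Corollary VII.1.11]{HT} such a $\Pi$ is tempered at every finite place. A non-tempered $\pi_\ell$ would be the Langlands quotient of a non-unitary principal series, and its base change would not be tempered.

\begin{theorem}\label{main}
Assume that $\mass(K)=1$ and that $\Gamma$ is torsion-free. Then $S$ is an optimal subset of $\SU(3)$ with $p+1$ elements.
\end{theorem}

\begin{proof}
Let $(\rho,H)$ be a non-trivial irreducible unitary representation of $\SU(3)$. Consider the functions $F$ from the vertices of $\calT$ to $H$ with
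$$F(\gamma v)=\rho(\gamma)F(v)\quad\text{for all }\gamma\in\Gamma.$$
By Lemma \ref{transitive} the map $F\mapsto(F(u),F(w))$ identifies the space of these functions with $H\oplus H$. The adjacency operator $A$ of $\calT$ acts on it by the matrix
\begin{equation}\label{block}
\begin{pmatrix}0&\rho(S)\\ \rho(S)^*&0\end{pmatrix}.
\end{equation}
Put $\theta:=\|\rho(S)\|$, which we may assume to be positive. Then there is an $F$ with $AF=\theta F$ and $F(u)\neq0$. We have to show that $\theta^2\leq4p$.

We first lift $F$ to $U(\A)$. Let $K'$ be a compact open subgroup of the group of finite adelic points of $U$ away from $p$, whose elements of reduced norm $1$ lie in $K^p$. For $\gamma\in U(\Q)\cap K'$ the number $\Nrd(\gamma)\in E$ is a unit at all primes not above $p$. It has norm $1$ and $E$ has only one prime above $p$, so it is a unit of $E$. Since $E$ has finitely many units, we can shrink $K'$ so that $U(\Q)\cap K'\subseteq\Gamma$.

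Extend $\rho$ to a unitary representation of $\Un(3)$. Define $\varphi\colon U(\A)\to H$ by
$$\varphi\bigl(\gamma\cdot(g_\infty,g_p,\kappa)\bigr):=\rho(g_\infty)^{-1}F(g_pu)$$
for $\gamma\in U(\Q)$ and $(g_\infty,g_p,\kappa)\in\Un(3)\times U(\Q_p)\times K'$, and by $0$ on all other elements. This is well defined because $U(\Q)\cap K'\subseteq\Gamma$. The coordinates of $\varphi$ lie in $L^2(U(\Q)\backslash U(\A))$, and one of them, say $f$, is non-zero. Under right translation by $\Un(3)$ it generates a multiple of the dual of $\rho$.

The function $f$ is right invariant under the stabilizer $B$ of $u$ in $U(\Q_p)$. The set $U(\Q_p)/B$ is the set of vertices of the type of $u$. On this set $A^2$ is an invariant operator of finite range, so it defines an element $h$ of the Hecke algebra of $(U(\Q_p),B)$. From $A^2F=\theta^2F$ we get $hf=\theta^2f$.

The quotient $U(\Q)\backslash U(\A)$ is compact, so $f$ has a non-zero projection to some irreducible subrepresentation $\pi$. Then $\pi_\infty$ is dual to $\rho$ and has dimension greater than $1$, and $\theta^2$ is an eigenvalue of $\pi_p(h)$. By Theorem \ref{ramanujan} the representation $\pi_p$ is weakly contained in $L^2(U(\Q_p))$. Hence $\theta^2$ is at most the norm of $A^2$ on $\ell^2(U(\Q_p)/B)$, which is $4p$.
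\end{proof}

\section{The genera of mass one}

We first exhibit groups that satisfy the assumptions of Theorem \ref{main}. Then we determine the set $S$ in one case with $p=2$.

\subsection{Four division algebras}

The pairs $(d,q)$ below are taken from \cite{PY}, where the same product of $L$-values and local factors gives the covolume of a lattice in $\SU(2,1)$.

\begin{prop}\label{four}
Let $(d,q)$ be one of $(1,5)$, $(2,3)$, $(15,2)$, $(7,2)$. In the first three cases let $K$ be standard of index $1$. In the last case let $K$ be standard with $K_2$ the pro-$2$ subgroup of index $7$. Then $\mass(K)=1$, and $\Gamma$ is torsion-free for every prime $p$ that ramifies in $E$.
\end{prop}

\begin{proof}
If $\chi$ has conductor $N$, then
$$L(-2,\chi)=-\frac13\sum_{j=1}^{N}\chi(j)\Bigl(\frac{j^3}{N}-\frac{3j^2}{2}+\frac{Nj}{2}\Bigr).$$
This gives the following values.
\[
\begin{array}{ccccc}
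(d,q)&N&L(-2,\chi)&(q-1)(q^2-1)&e\\ \hline
(1,5)&4&-1/2&96&1\\
(2,3)&8&-3&16&1\\
(15,2)&15&-16&3&1\\
(7,2)&7&-16/7&3&7
\end{array}
\]
In each row Proposition \ref{mass} yields $\mass(K)=1$.

Suppose that $\gamma\in\Gamma$ has prime order $\ell$. The scalars in $G(\Q)$ are the cube roots of unity in $E$, so $\gamma\notin E$. Then $E(\gamma)\cong E(\zeta_\ell)$ is a subfield of $D$ of degree $3$ over $E$. This forces $\ell=7$ and $E=\Q(\sqrt{-7})$. But in that case $\Gamma$ embeds into the pro-$2$ group $K_2$, a contradiction.
\end{proof}

The primes that ramify in these four fields are $2$, $3$, $5$ and $7$. Together with Theorem \ref{main} we obtain the following.

\begin{theorem}\label{exist}
For $k\in\{3,4,6,8\}$ the group $\SU(3)$ has an optimal subset with $k$ elements.
\end{theorem}

\subsection{An explicit set of three matrices}

Let $\omega:=e^{2\pi i/3}$ and $r:=\sqrt{-2}=i\sqrt2$. Put $E=\Q(r)$, $\beta:=1+r$ and $\alpha:=\beta/\overline{\beta}$, so that $\beta\overline{\beta}=3$ and $\alpha\overline{\alpha}=1$.

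We use a cyclic presentation of $D$, of the kind described in \cite{BFG}. Let $L:=E(\zeta_7+\zeta_7^{-1})$, let $\sigma$ generate the Galois group of $L/E$, and put
$$D:=L\oplus Lz\oplus Lz^2,\qquad z^3=\alpha,\qquad zl=\sigma(l)z\quad(l\in L).$$
The primes $\beta$ and $\overline{\beta}$ are inert in $L$ and $\alpha$ has valuation $\pm1$ there, so $D$ ramifies at both. The prime $7$ is inert in $E$ and $\alpha^8\equiv1\pmod 7$, so $\alpha$ is a cube in $E_7$. At all other primes $L/E$ is unramified and $\alpha$ is a unit. Hence $D$ is the algebra that belongs to $(d,q)=(2,3)$.

The rules $l^*=\overline{l}$ and $z^*=z^{-1}$ define an involution. It is positive, since $\Trd(g^*g)=\sum_j\tr_{L/E}(l_j\overline{l}_j)$ for $g=\sum_jl_jz^j$. Note that $z\in U(\Q)$ and $\Nrd(z)=\alpha$. Let $K$, $\Gamma$ and $S$ be as in Proposition \ref{four}, with $p=2$.

\begin{lemma}\label{xy}
There are $x,y\in U(\Q)$ with $x^3=y^3=\alpha$ such that $S=\{1,xy^{-1},x^{-1}y\}$ and
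$$\Trd(xy^{-1})=\frac{m}{r},\qquad\Trd(xy)=\frac{\beta n}{r}$$
for some $m,n\in\Z[r]$ of odd norm.
\end{lemma}

\begin{proof}
Choose $\kappa\in U(\A_f)$ of reduced norm $\alpha$ such that $\kappa_\ell\in P_\ell$ for $\ell\neq2,3$ and $\kappa_2$ fixes $u$. One can take $\kappa_\ell=z$ for $\ell=3$ and for almost all $\ell$, and $\diag(1,\alpha,1)$ in suitable coordinates at the remaining primes. Then $z\kappa^{-1}$ lies in $G(\A_f)$. By Lemma \ref{transitive} it lies in $\gamma K(u)$ for some $\gamma\in G(\Q)$. So $x:=\gamma^{-1}z$ has reduced norm $\alpha$, fixes $u$, and lies in $P_\ell$ for all $\ell\neq2,3$. Since $K_3=G(\Q_3)$, the element $\alpha^{-1}x^3$ belongs to $\Gamma$. It fixes $u$, so $x^3=\alpha$. In the same way we find $y$ with these properties for the vertex $w$. Then $xy^{-1}$ and $x^{-1}y$ lie in $\Gamma$.

As $\alpha$ is not a cube in $E$, the elements $x$ and $y$ are not central. They therefore act on $\calT$ with order $3$. An automorphism of order $3$ of the $3$-regular tree fixes no edge. So $u$ is the only fixed point of $x$, and $w$ is the only fixed point of $y$. The neighbors of $u$ are $w$, $xw=xy^{-1}w$ and $x^{-1}w=x^{-1}yw$, which determines $S$.

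The fixed points of $x$ and $y^{\pm1}$ have distance $1$, so $xy^{\pm1}$ is hyperbolic with translation length $2$. By Remark \ref{tree} (3) its reduced trace has valuation $-1$ at $r$. It is integral at the primes above $\ell\neq2,3$, because $x,y\in P_\ell$. At $\beta$ and $\overline{\beta}$ the completion of $D$ is a division algebra, so there the valuation of $\Trd(g)$ is at least one third of that of $\Nrd(g)$. We have $\Nrd(xy^{-1})=1$ and $\Nrd(xy)=\alpha^2$, and valuations are integers. So both traces are integral at $\beta$ and $\overline{\beta}$, and $\beta$ divides $\Trd(xy)$.
\end{proof}

For $c\in\C$ let $\mu(c):=\max_j\bigl(-2\re(c\,\omega^j)\bigr)$. Then $\mu(c)\geq|c|$, and $\mu(c)$ is the largest root of
$$f_c(Z):=Z^3-3|c|^2Z+2\re(c^3).$$

\begin{lemma}\label{pairs}
Let $X,Y\in\SU(3)$ both have the eigenvalues $1,\omega,\omega^2$. Put $t:=\tr(XY^{-1})$ and $\tau:=\tr(XY)$. Then $\mu(t)+\mu(\tau)\leq3$. If the inequality is strict, then every other such pair with the same $t$ and $\tau$ is conjugate to $(X,Y)$ or to the pair of transposes $(X^{T},Y^{T})$.
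\end{lemma}

\begin{proof}
We may assume that $X=\diag(1,\omega,\omega^2)$ and $Y=WXW^*$ with a unitary matrix $W=(W_{jl})_{0\leq j,l\leq2}$. Then $\tr(X^aY^b)=\sum_{j,l}\omega^{aj+bl}|W_{jl}|^2$, and Fourier inversion gives
\begin{equation}\label{moduli}
9\,|W_{jl}|^2=3+2\re(t\,\omega^{l-j})+2\re(\tau\,\omega^{-j-l}).
\end{equation}
The pair $(l-j,-j-l)$ takes all values modulo $3$. So the smallest of these nine numbers is $3-\mu(t)-\mu(\tau)$.

Suppose that it is positive. Multiplying $W$ by unitary diagonal matrices on either side does not change the conjugacy class of $(X,Y)$. So we may assume that the first row of $W$ is positive. The three numbers $W_{0l}W_{1l}$ then have sum $0$ and prescribed non-zero absolute values. This determines them up to a common rotation and complex conjugation. The first two rows determine the third one up to a scalar. Finally, replacing $W$ by $\overline{W}$ replaces $(X,Y)$ by $(X^T,Y^T)$.
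\end{proof}

\begin{theorem}\label{explicit}
There are $X,Y\in\SU(3)$, both with eigenvalues $1,\omega,\omega^2$, such that
$$\tr(XY^{-1})=\frac{\sqrt{-2}}{2},\qquad(\tr XY)^3=\frac{6+3\sqrt{-2}}{4}.$$
For every such pair the set $\{1,XY^{-1},X^{-1}Y\}$ is optimal.
\end{theorem}

\begin{proof}
Let $x,y,m,n$ be as in Lemma \ref{xy}. Fix a cube root of $\alpha$ in $\C$ and put $X_0:=\alpha^{-1/3}x$ and $Y_0:=\alpha^{-1/3}y$. Both $x$ and $y$ have reduced characteristic polynomial $Z^3-\alpha$. So $X_0$ and $Y_0$ satisfy the assumptions of Lemma \ref{pairs}. The set $S=\{1,X_0Y_0^{-1},X_0^{-1}Y_0\}$ is optimal by Theorem \ref{main}. For the traces we have
$$t=\frac mr,\qquad|\tau|^2=\frac32|n|^2,\qquad\tau^3=\frac{\beta^3n^3}{\alpha^2r^3}=\frac34(2+r)\,n^3.$$
We determine $m$ and $n$ from the inequality $\mu(t)+\mu(\tau)\leq3$.

If $m=\pm1$, then $f_t=Z^3-\frac32Z$ and $\mu(t)=\sqrt{3/2}$. Otherwise $|m|^2\geq3$ and $\mu(t)\geq|t|\geq\sqrt{3/2}$. In both cases $|\tau|\leq\mu(\tau)<2$. So $|n|^2<3$, which means $n=\pm1$, and
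$$f_\tau=Z^3-\tfrac92Z+3n.$$
For $n=-1$ we get $f_\tau(2)<0$, contradicting $\mu(\tau)<2$. Hence $n=1$. Now $f_\tau(1.5)<0<f_\tau(1.7)$ and $f_\tau$ increases for $Z\geq1.5$. So $1.5<\mu(\tau)<1.7$.

It follows that $|t|\leq\mu(t)<1.5$, so $|m|^2\in\{1,3\}$. If $|m|^2=3$, then $m=\pm1\pm r$ and $f_t=Z^3-\frac92Z\pm1$. This polynomial is negative at $1.5$, a contradiction. Hence $m=\pm1$ and $t=\pm r/2$. Interchanging $X_0$ and $Y_0$ replaces $t$ by $\overline{t}=-t$, keeps $\tau$, and replaces $S$ by $S^{-1}$. So we may assume that $t=r/2$. This proves the existence.

Let $(X,Y)$ be any pair as in the statement. Multiplying both matrices by the same power of $\omega$ does not change $XY^{-1}$ or $X^{-1}Y$, so we may assume that $\tr(XY)=\tau$. We have $\mu(t)+\mu(\tau)<\sqrt{3/2}+1.7<3$. By Lemma \ref{pairs} the pair $(X,Y)$ is conjugate to $(X_0,Y_0)$ or to $(X_0^T,Y_0^T)=(\overline{X}_0^{\,-1},\overline{Y}_0^{\,-1})$. So the set $\{1,XY^{-1},X^{-1}Y\}$ is conjugate to $S$ or to $\overline{S}$. Both are optimal by Remark \ref{invariance}.
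\end{proof}

\begin{remark}
To write down such a pair, take $X=\diag(1,\omega,\omega^2)$ and $Y=WXW^*$, where $W$ is any unitary matrix satisfying \eqref{moduli} for $t=r/2$ and the principal cube root $\tau$ of $(6+3r)/4$. Numerically
$$(|W_{jl}|^2)\approx\begin{pmatrix}0.5998&0.1120&0.2882\\0.3842&0.1521&0.4637\\0.0160&0.7359&0.2481\end{pmatrix}.$$
The phases are found by closing the triangle in the proof of Lemma \ref{pairs}.
\end{remark}

\section{Optimal sets on homogeneous spaces}\label{list}

The following table lists the optimal sets $S$ obtained above. In each case $\langle S\rangle=\Gamma$ is free of rank $p$.
\[
\begin{array}{cccccc}
E&q&e&p&k=|S|&2\sqrt{k-1}/k\\ \hline
\Q(\sqrt{-1})&5&1&2&3&2\sqrt2/3\\
\Q(\sqrt{-2})&3&1&2&3&2\sqrt2/3\\
\Q(\sqrt{-15})&2&1&3&4&\sqrt3/2\\
\Q(\sqrt{-15})&2&1&5&6&\sqrt5/3\\
\Q(\sqrt{-7})&2&7&7&8&\sqrt7/4
\end{array}
\]

\begin{corollary}\label{spaces}
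Let $S$ be one of these sets. Let $M$ be a homogeneous space of $\SU(3)$ of positive dimension, for instance $\SU(3)$, $\PU(3)$, $S^5$ or $\mathbb{P}^2(\C)$. Then
$$\frac1k\|\rho_M(S)\|=\frac{2\sqrt{k-1}}{k}.$$
In particular, for $k\in\{3,4,6,8\}$ this number is the minimum of the norm of the averaging operator on $L^2_0(S^5)$ over all sets of $k$ rotations.
\end{corollary}

\begin{proof}
The representation $\rho_M$ is a sum of non-trivial irreducible representations, which gives the upper bound. Proposition \ref{lower}, applied to $\SU(3)$ and to $\SO(6)$, gives the lower bounds.
\end{proof}

We also get the exact rate of equidistribution of the orbits of $\Gamma$, as computed for $S^2$ in \cite{LPS, PLP}. For $n\geq1$ let $S_n$ be the set of all $\gamma\in\Gamma$ that move $u$ by distance $2n$. It is symmetric and has $(p+1)p^{2n-1}$ elements, namely the products $s_1s_2^{-1}\cdots s_{2n-1}s_{2n}^{-1}$ with $s_j\in S$ and $s_j\neq s_{j+1}$.

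\begin{corollary}
For $M$ as in Corollary \ref{spaces} and all $n\geq1$,
$$\frac{1}{|S_n|}\|\rho_M(S_n)\|=\Bigl(1+2n\,\frac{p-1}{p+1}\Bigr)p^{-n}.$$
\end{corollary}

\begin{proof}
Summation over the vertices at distance $2n$ in $\calT$ is the operator $Q(A)$, where $Q$ is the polynomial with
$$Q(2\sqrt p\cos\phi)=p^n\,\frac{\sin(2n+1)\phi-p^{-1}\sin(2n-1)\phi}{\sin\phi}.$$
The right hand side is a cosine polynomial with non-negative coefficients. So the maximum of $|Q|$ on $[-2\sqrt p,2\sqrt p]$ is
$$Q(2\sqrt p)=p^n\bigl(2n+1-(2n-1)/p\bigr).$$

For non-trivial irreducible $\rho$ the matrix \eqref{block} has its spectrum in this interval, and $\rho(S_n)$ is the upper left block of $Q$ applied to that matrix. Hence $\|\rho_M(S_n)\|\leq Q(2\sqrt p)$. On the other hand $\ell^2(\Gamma)\cong\ell^2(\Gamma u)$, so $\|\lambda(S_n)\|=Q(2\sqrt p)$. Proposition \ref{lower} now gives equality, and we divide by $|S_n|$.
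\end{proof}

\end{document}
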